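\documentclass{amsart}

\numberwithin{equation}{section}

\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator*{\forkindep}{\raise0.2ex\hbox{\ooalign{\hidewidth$\vert$\hidewidth\cr\raise-0.9ex\hbox{$\smile$}}}}
\newcommand{\ind}{\forkindep\nolimits}
\newcommand{\Nb}{\mathcal N}
\newcommand{\Oo}{\mathcal O}
\newcommand{\mm}{\mathfrak m}

\title[On fields of finite burden]{On supersimplicity and definable topologies in fields of finite burden}
\author{Claude}
\date{Autonomous unpublished manuscript}

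\begin{document}

\begin{abstract}
We show that an infinite field of finite burden, with arbitrary additional structure, either is supersimple, of SU-rank equal to its burden, or admits a definable V-topology. This removes the NIP assumption from a theorem of Johnson on dp-finite fields. The first case occurs exactly when the additive group has generically simple generics. We deduce that the $\ell$-th powers have finite index in any inp-minimal field, which answers a question of Chernikov and Simon.
\end{abstract}
\maketitle

\section*{Introduction}

One expects an NTP$_2$ structure to combine a simple part with orders and valuations of the kind met in NIP. Much of the evidence comes from fields of finite burden. These include pseudofinite fields, ultraproducts of the $p$-adics (\cite{Che}), bounded pseudo real closed fields (\cite{Mon}) and algebraically closed fields with several valuations (\cite{Jmv}); see \cite{MR} for further examples. Each of the fields just listed is supersimple or has a definable order or valuation. General results have mostly come from chain conditions on subgroups (\cite{CKS}). Under NIP far more is known: Johnson \cite{J5} proves that an unstable dp-finite field has a definable V-topology, and this is a central step in his classification of dp-finite fields (\cite{J6}). His construction relies on NIP, and Chernikov and Simon \cite{CS} point out the lack of a substitute even in burden one.

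We prove the expected dichotomy in general (Theorem \ref{th_main}): \emph{an infinite field of finite burden $r$, possibly with extra structure, either is supersimple of SU-rank $r$ or admits a definable V-topology.} In particular, such a field is supersimple as soon as it does not have the strict order property. Simon \cite{Sim} introduced groups with generically simple generics as a class of NTP$_2$ groups whose generic types behave as in simple theories. For fields of finite burden, this condition on the additive group turns out to be exactly what separates the two cases. It also follows that every pseudofinite expansion of a field which has finite burden is supersimple, and that in burden $r$ the group $K^\times/(K^\times)^\ell$ is infinite for at most $r-1$ primes $\ell$. The case $r=1$ solves \cite[Problem 19]{CS}.

The first section fixes notation. In the second, we define wide subsets of the field and study their difference sets. The definition is modeled on Johnson's coordinate configurations and heavy sets (\cite{J1}). He establishes their properties using NIP and the sub-additivity of dp-rank, and then builds a group of infinitesimals. We use neither NIP nor any additivity of burden. In place of the infinitesimals, we prove a packing lemma, which shows that the difference sets of wide sets form a group topology up to finitely many translates.

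The third section splits according to whether all those difference sets are syndetic. If they are, an amenability argument shows that no wide set divides, and supersimplicity follows. (The closest result in this direction is that of Fornasiero, Kaplan and Matthews \cite{FKM}, who show that a geometric field already known to be simple has SU-rank one.) If they are not, we construct a proper subring of finite weight in the sense of \cite{J5}, and pass from it to a valuation by Johnson's method.

\section{Preliminaries}

Throughout, $T$ is a complete one-sorted theory expanding that of an infinite field, and $K$ is its monster model. The letter $M$ denotes a small submodel. Definable sets may use parameters, and type-definable sets are defined over small sets. A family of sets is \emph{uniformly definable} if it consists of instances of a single formula. It is \emph{$k$-inconsistent} if any $k$ members with distinct indices have empty intersection. The image of a $k$-inconsistent family under a map with fibers of size at most $e$ is $ek$-inconsistent.

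An \emph{inp-pattern} of depth $d$ in $K^l$ is an array $(X_{i,j}:i<d,j<\omega)$ of subsets of $K^l$ such that each row $(X_{i,j}:j<\omega)$ is uniformly definable and $k_i$-inconsistent for some $k_i$, and each \emph{path} $\bigcap_{i<d}X_{i,\eta(i)}$, for $\eta:d\to\omega$, is non-empty. The \emph{burden} of $T$ is the supremum of the depths of inp-patterns in $K$, and \emph{inp-minimal} means of burden one. Except in Section \ref{sec_questions}, \emph{we assume that $T$ has finite burden $r$.}

\begin{fact}[\cite{Che}, Section 2]\label{f_strong}
For every $l$, there is no inp-pattern of infinite depth in $K^l$. In particular, $T$ is NTP$_2$.
\end{fact}

We write $a\ind_C b$ if $\tp(a/Cb)$ does not fork over $C$, and refer to \cite{Wag} for simple theories. In any theory, non-dividing is left transitive: if $C\subseteq C'$, $\tp(a/C')$ does not divide over $C$ and $\tp(b/C'a)$ does not divide over $Ca$, then $\tp(ab/C')$ does not divide over $C$.

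A \emph{grid} in $K^n$ is a product $I_1\times\cdots\times I_n$ of countably infinite subsets of $K$. An \emph{$m$-grid} is a product of sets of size $m$. Following \cite{J1}, a type-definable set is \emph{broad} if it contains a grid. Suppose that $p_1,\ldots,p_n$ are non-algebraic global $M$-invariant $1$-types. Then the restriction of $p_1\otimes\cdots\otimes p_n$ to any small set is broad, as one sees by realizing $p_1^{(\omega)}\otimes\cdots\otimes p_n^{(\omega)}$. The next lemma is a variant of the array-dividing argument of Ben Yaacov and Chernikov \cite{BYC}.

\begin{lemma}\label{lem_grid}
Let $p_1,\ldots,p_n$ be as above and let $(a^i:i<\omega)$ be a Morley sequence of $p_1\otimes\cdots\otimes p_n$ over $M$. Let $\pi(y;x)$ be a partial type over $M$, where $y$ may be infinite. If $\bigcup_{i<\omega}\pi(y;a^i)$ is consistent, then $\pi(b;x)$ defines a broad set for some $b$.
\end{lemma}
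\begin{proof}
Let $q=q_1\otimes\cdots\otimes q_n$ be a product of $M$-invariant types in finite tuples of variables $x_1,\ldots,x_n$. Say that $\phi(y;x_1,\ldots,x_n)\in L(M)$ is \emph{consistent along $q$} if its instances on an infinite Morley sequence of $q$ over $M$ are jointly consistent. Assume that this holds, and fix $l\leq n$ and $k\geq 1$. We claim that
\[\phi'=\bigwedge_{j<k}\phi(y;x_1,\ldots,x_{l-1},x_{l,j},x_{l+1},\ldots,x_n)\]
is consistent along the type $q'$ obtained from $q$ by replacing $q_l$ with $q_l^{(k)}$.

If not, there is $m$ such that the instances of $\phi'$ on any Morley sequence of $q'$ of length $m$ are inconsistent. Take a Morley sequence $(d^i:i<\omega)$ over $M$ of the type obtained by replacing $q_l$ with $q_l^{(\omega)}$. Let $d^i_j$ be the subtuple of $d^i$ in which only the $j$-th term of the $l$-th factor is kept, together with the other factors. For $s,j<\omega$, let $X_{s,j}$ be defined by
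\[\bigwedge_{sm\leq i<(s+1)m}\phi(y;d^i_j).\]
The rows are $k$-inconsistent by the choice of $m$. The paths are non-empty, since $(d^i_{\eta(i)}:i<\omega)$ is a Morley sequence of $q$ for every $\eta$. This contradicts Fact \ref{f_strong} and proves the claim.

Now let $\phi$ be a finite conjunction of formulas from $\pi$, and apply the claim for $l=1,\ldots,n$ in turn. We obtain $b$ such that $\phi(b;x)$ holds on a $k$-grid. As $\phi$ and $k$ are arbitrary, compactness finishes the proof.
\end{proof}

\subsection{Sumsets and topologies}

Translates are always additive. For $X,Y\subseteq K$ and $c\in K$, we write $cX$ for the dilate of $X$, and $\Sigma_mX$ for the sum $X+\cdots+X$ of $m$ copies. We set
\[X\ominus Y=\{x\in K:x+Y\subseteq X\},\]
so that $(X\ominus Y)\ominus Y'=X\ominus(Y+Y')$. If $X$ is type-definable and $Y$ is small, then $X\ominus Y$ is type-definable.

Write $X\lesssim Y$ if finitely many translates of $Y$ cover $X$. This relation is transitive and compatible with sums and dilations. The set $X$ is \emph{syndetic} if $K\lesssim X$, and \emph{symmetric} if $0\in X=-X$. A set is \emph{$Y$-separated} if no difference of two distinct elements of it lies in $Y$. If $Y$ is symmetric and $X\not\lesssim Y$, then $X$ has an infinite $Y$-separated subset.

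Being abelian, the group $(K,+)$ has a translation-invariant finitely additive probability measure defined on all of its subsets. We will combine this with a theorem of Erd\H os.

\begin{fact}[\cite{Erd}]\label{f_erdos}
For all $d,m$ and $\epsilon>0$, there is $N$ such that every subset of $\{0,\ldots,N-1\}^d$ of size at least $\epsilon N^d$ contains a product of $d$ sets of size $m$.
\end{fact}

A \emph{V-topology} on a field is the topology induced by a non-trivial valuation or absolute value. A set is \emph{bounded} if, for every neighborhood $U$ of $0$, it is contained in some dilate of $U$. Finite unions, sums and products of bounded sets are bounded, and the field is unbounded. There are bounded neighborhoods of $0$, and if $U$ is any neighborhood of $0$, then the set of inverses of elements outside $U$ is bounded.

The topology is \emph{definable} if some definable family of sets is a basis of neighborhoods of $0$. Being such a basis for a V-topology is a first-order property of a family (\cite[Section 3]{PZ}). So if $K$ has a definable V-topology, then it has one defined over any given $M$, and every model of $T$ has one.

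\begin{fact}[\cite{EP}, Sections 3.1 and 3.2]\label{f_val}
\leavevmode
\begin{enumerate}
\item The integral closure in $K$ of a subring $R$ is the intersection of the valuation rings of $K$ containing $R$. If $R$ is not a field, one of these is different from $K$.
\item Let $\Oo_1,\ldots,\Oo_d$ be pairwise incomparable valuation rings of $K$, with maximal ideals $\mm_i$, and let $D=\bigcap_i\Oo_i$. Then the ideals $D\cap\mm_i$ are distinct, they are exactly the maximal ideals of $D$, and $\Oo_i$ is the localization of $D$ at $D\cap\mm_i$.
\end{enumerate}
\end{fact}

\section{Wide sets}

For any $n$, let $\sigma:K^n\to K$ be the sum of the coordinates.

\begin{defi}
A \emph{chart} of dimension $n$ is a broad definable set $P\subseteq K^n$ such that the fibers of $\sigma|_P$ have bounded finite size.
\end{defi}

The field $K$ is a chart of dimension one. If a chart $P$ contains the grid $I_1\times\cdots\times I_n$, then the rows
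\[\big(\sigma(\{x\in P:x_i=c\}):c\in I_i\big),\qquad 1\leq i\leq n,\]
form an inp-pattern, so $n\leq r$. From now on, $n$ is the largest dimension of a chart, and a chart of dimension $n$ is called \emph{maximal}.

\begin{defi}
Let $P$ be a maximal chart. A \emph{$P$-block} is a set $c+\sigma(G)$, where $c\in K$ and $G\subseteq P$ is a grid. A subset of $K$ is \emph{$P$-wide} if it is type-definable and contains a $P$-block.
\end{defi}

Blocks are countably infinite, and a translate of a $P$-wide set is $P$-wide. The following lemma and proposition correspond to results on critical sets in \cite[Section 4]{J1}.

\begin{lemma}\label{lem_shift}
Let $W$ be $P$-wide and let $Z\subseteq K$ be infinite and type-definable. There is a countably infinite $J\subseteq Z$ such that $W\ominus J$ is $P$-wide.
\end{lemma}
\begin{proof}
Translating $W$, we may assume that $\sigma(G)\subseteq W$ for a grid $G=I_1\times\cdots\times I_n\subseteq P$. Let $M$ contain the sets $I_l$ and the parameters of $P$, $W$ and $Z$. Choose non-algebraic global types $p_l$ finitely satisfiable in $I_l$. Then $p=p_1\otimes\cdots\otimes p_n$ is finitely satisfiable in $G$, so it implies $x\in P$ and $\sigma(x)\in W$. Take $z\in Z\setminus M$ and a Morley sequence $(a^i:i<\omega)$ of $p$ over $Mz$. Put $s_i=\sigma(a^i)-z$.

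We show by induction on $i$ that $z\notin\acl(Ms_{<i})$. Let $B=Ms_{<i}$ and suppose that $z\notin\acl(B)$, but $z\in\acl(Bs_i)$. Choose $\theta(u,v)\in\tp(z,s_i/B)$ and $k$ such that $\theta(u,v)$ has at most $k$ solutions $u$ for every $v$. The sum map has fibers of bounded finite size on
\[P'=\{(x,u)\in P\times K:\ \models\theta(-u,\sigma(x)+u)\},\]
because the value of $\sigma(x)+u$ leaves at most $k$ choices for $u$, and each leaves boundedly many choices for $x$.

Since $a^i$ realizes $p|_{Bz}$, the type $p$ contains $\theta(z,\sigma(x)-z)$. Let $J'$ be a countably infinite set of conjugates of $z$ over $B$. By invariance, $p$ contains $\theta(z',\sigma(x)-z')$ for all $z'\in J'$. If $G'$ is a grid of realizations of $p|_{BJ'}$, then $G'\times(-J')\subseteq P'$. Thus $P'$ is a chart of dimension $n+1$. This contradiction completes the induction.

Hence $z$ has infinitely many distinct conjugates $z=z_0,z_1,\ldots$ over $Ms_{<\omega}$. They lie in $Z$. As $s_i+z\in W$, we have
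\[\sigma(a^i)-z_0+z_j=s_i+z_j\in W\qquad\text{for all }i,j<\omega.\]
Let $\pi(y_0,y_1,\ldots;x)$ say that the $y_j$ are distinct elements of $Z$, that $x\in P$, and that $\sigma(x)-y_0+y_j\in W$ for all $j$. By Lemma \ref{lem_grid}, there are $(b_j:j<\omega)$ and a grid $G''$ on which $\pi(b_0,b_1,\ldots;x)$ holds. Set $J=\{b_j:j<\omega\}$. Then $W\ominus J$ contains the $P$-block $-b_0+\sigma(G'')$.
\end{proof}

\begin{prop}\label{prop_shift}
Let $W$ be $P$-wide and let $X\subseteq K^n$ be broad. There is a grid $G\subseteq X$ such that $W\ominus\sigma(G)$ is $P$-wide.
\end{prop}
\begin{proof}
Start with a grid $I_1\times\cdots\times I_n\subseteq X$ and replace its sides one at a time. Suppose that $J_1\times\cdots\times J_{l-1}\times I_l\times\cdots\times I_n\subseteq X$ and that $W'=W\ominus(J_1+\cdots+J_{l-1})$ is $P$-wide. The set
\[Z=\{z:J_1\times\cdots\times J_{l-1}\times\{z\}\times I_{l+1}\times\cdots\times I_n\subseteq X\}\]
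is type-definable and contains $I_l$. Lemma \ref{lem_shift}, applied to $W'$ and $Z$, gives $J_l$.
\end{proof}

Taking for $X$ another maximal chart $P'$, we see that a $P$-wide set contains a $P'$-block. So the notion does not depend on $P$. We will simply say \emph{wide}, and a \emph{block} will be a $P$-block for some maximal chart $P$. Since non-zero dilates of maximal charts are maximal charts, non-zero dilates of wide sets are wide.

\begin{cor}\label{cor_meet}
Let $W$ and $W'$ be wide. There is a block $A\subseteq W'$ such that $W\ominus A$ is wide. In particular, $W\cap(W'+b)$ is wide for some $b$.
\end{cor}
\begin{proof}
For some $c$, the set $X=\{x\in P:c+\sigma(x)\in W'\}$ is broad. Take $G\subseteq X$ as in Proposition \ref{prop_shift} and let $A=c+\sigma(G)$. For any $b\in W\ominus A$, the block $b+A$ lies in $W\cap(W'+b)$.
\end{proof}

\subsection{Difference sets}

\begin{defi}
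Let $\Nb$ be the collection of definable subsets of $K$ which contain $W-W$ for some wide $W$.
\end{defi}

By compactness, $W$ can be taken definable. Hence every member of $\Nb$ contains a symmetric member of $\Nb$. All members are infinite, and $\Nb$ is closed under non-zero dilations. It is also closed under finite intersections: if $V=W\cap(W'+b)$ is wide, then $V-V$ lies in both $W-W$ and $W'-W'$.

The next statement is our substitute for the group of infinitesimals.

\begin{lemma}\label{lem_pack}
Let $W$ be wide and definable, and let $k\geq 1$. There are a wide definable $Y$ and an integer $N$ with the following property: for any $c_1,\ldots,c_N\in Y-Y$, some translate of $W$ contains $c_j$ for at least $k$ values of $j$.
\end{lemma}
\begin{proof}
Assume not. Then by compactness, every wide set contains elements $g_j,h_j$, for $j<\omega$, such that no translate of $W$ contains $g_j-h_j$ for $k$ values of $j$.

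We define wide sets $W_0=W,W_1,\ldots,W_{r+1}$. Given $W_i$, Corollary \ref{cor_meet} provides a block $A_i$ such that $W_i\ominus A_i$ is wide. Choose $g_{i,j},h_{i,j}\in W_i\ominus A_i$ as in the previous paragraph, and put
\[E_i=\{g_{i,j},h_{i,j}:j<\omega\},\qquad W_{i+1}=W_i\ominus E_i.\]
As $E_i+A_i\subseteq W_i$, the set $W_{i+1}$ contains $A_i$, so it is wide.

Pick $w\in W_{r+1}$. Then $w+E_0+\cdots+E_r\subseteq W$. For $i\leq r$ and $j<\omega$, let
\[X_{i,j}=\{x:g_{i,j}-h_{i,j}\in x+W\}.\]
The rows are $k$-inconsistent. Given $\eta$, let $x=-w-\sum_{i\leq r}h_{i,\eta(i)}$. For every $i$,
\[g_{i,\eta(i)}-h_{i,\eta(i)}-x=w+g_{i,\eta(i)}+\sum_{l\neq i}h_{l,\eta(l)}\in W.\]
So all paths are non-empty and we have an inp-pattern of depth $r+1$, which is impossible.
\end{proof}

\begin{prop}\label{prop_sum}
For every $U\in\Nb$ and $m\geq 1$, there is a symmetric $V\in\Nb$ with $\Sigma_mV\lesssim U$.
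\end{prop}
\begin{proof}
By iterating, it is enough to treat $m=2$. Let $W$ be wide and definable with $W-W\subseteq U$. Use Lemma \ref{lem_pack} three times, to obtain $(Y_1,N_1)$ from $(W,2)$, then $(Y_2,N_2)$ from $(Y_1,N_1)$, and finally $(Y_3,N_3)$ from $(Y_1,N_2)$. Set
\[V=(Y_2-Y_2)\cap(Y_3-Y_3).\]
Consider $N_3$ elements $c_j=a_j-b_j$ with $a_j,b_j\in V$. For $N_2$ of the indices, the $a_j$ lie in one translate of $Y_1$. For $N_1$ of these indices, the $b_j$ also lie in one translate of $Y_1$. The corresponding $c_j$ lie in one translate of $Y_1-Y_1$, so two of them lie in one translate of $W$. Thus $V+V=V-V$ has no infinite $(W-W)$-separated subset, and $V+V\lesssim W-W$.
\end{proof}

\section{The dichotomy}

\subsection{The supersimple case}

In this subsection, we assume that every member of $\Nb$ is syndetic.

\begin{prop}\label{prop_nodiv}
No uniformly definable family $(W_j:j<\omega)$ of wide sets is $k$-inconsistent, for any $k$.
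\end{prop}
\begin{proof}
Fix a maximal chart $P$, defined over $M$. Call a definable set \emph{$m$-wide} if it contains a translate of $\sigma(G)$ for some $m$-grid $G\subseteq P$. This is an $M$-definable condition on the parameters of the set. By compactness, a definable set is wide if and only if it is $m$-wide for all $m$.

We first check that for wide definable $W$ and $W'$, the definable set
\[D_m(W,W')=\{b:W\cap(W'+b)\text{ is $m$-wide}\}\]
is syndetic. By Corollary \ref{cor_meet}, choose $b_0$ such that $V=W\cap(W'+b_0)$ is wide, and then a block $A$ such that $Q=V\ominus A$ is wide. For $q,q'\in Q$, the block $q+A$ lies in $W\cap(W'+b_0+q-q')$. So $D_m(W,W')-b_0$ contains $Q-Q$. It belongs to $\Nb$ and is therefore syndetic.

Now suppose that the sets $W_j=\phi(K;a_j)$ are wide and $k$-inconsistent. We show by induction on $d\geq 1$ that there is an array $(X_{i,j}:i<d,j<\omega)$ of instances of $\phi(x-u;y)$, with $k$-inconsistent rows and wide paths. For $d=r+1$, this is a contradiction.

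The case $d=1$ is given. Take such an array with $d$ rows and append the row $X_{d,j}=W_j$. Being wide is a type-definable condition over $M$. So by Ramsey's theorem and compactness, we may assume that the $d+1$ rows of parameters are mutually indiscernible over $M$, while all rows are still $k$-inconsistent, and the sets $X_{d,j}$ and the paths through the first $d$ rows are still wide.

Fix $m$. For $\eta\in\omega^{d+1}$, put
\[D_\eta=D_m\Big(\bigcap_{i<d}X_{i,\eta(i)},\ X_{d,\eta(d)}\Big).\]
These sets are syndetic and conjugate over $M$. Hence there is $e$ such that each has $e$ translates covering $K$. If $\mu$ is a translation-invariant finitely additive probability measure on $K$, then $\mu(D_\eta)\geq 1/e$ for all $\eta$. Let $N$ be given by Fact \ref{f_erdos} for $d+1$, $m$ and $1/e$. By averaging, some $b\in K$ lies in $D_\eta$ for at least $N^{d+1}/e$ tuples $\eta\in\{0,\ldots,N-1\}^{d+1}$. Thus there are sets $J_0,\ldots,J_d$ of size $m$ such that $b\in D_\eta$ for all $\eta\in J_0\times\cdots\times J_d$.

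Restrict the $i$-th row to $J_i$ and translate the last row by $b$. This gives $d+1$ rows of length $m$ which are $k$-inconsistent and whose paths are all $m$-wide. As $m$ was arbitrary, compactness yields the required array.
\end{proof}

\begin{prop}\label{prop_simple}
The theory $T$ is supersimple and $K$ has SU-rank $r$.
\end{prop}
\begin{proof}
Let $I_1\times\cdots\times I_n$ be a grid in a maximal chart $P$, and let $B$ be a small set containing the $I_l$ and the parameters of $P$. The set
\[Z=\{z:\{z\}\times I_2\times\cdots\times I_n\subseteq P\}\]
is infinite and type-definable over $B$. We claim that
\begin{equation}\label{eq_rankone}
\text{a formula which divides over $B$ has only finitely many solutions in $Z$.}
\end{equation}
Indeed, let $(a_j:j<\omega)$ witness that $\phi(x;a_0)$ divides over $B$. The sets $\sigma(\{x\in P:\ \models\phi(x_1;a_j)\})$ are $k$-inconsistent for some $k$. If $\phi(K;a_0)\cap Z$ were infinite, they would all be wide, contrary to Proposition \ref{prop_nodiv}.

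Next we show that $K$ is internal to $Z$, using linear combinations as in \cite{DG}. Suppose that $(z_1,\ldots,z_l)\mapsto\sum_i c_iz_i$ is injective on $Z^l$. By compactness, it is injective on $X^l$ for some definable $X\supseteq Z$. Then $c_1X\times\cdots\times c_lX$ is a chart, so $l\leq n$. Choose such $c_1,\ldots,c_l$ with $l$ maximal and add them to $B$; this preserves \eqref{eq_rankone}. For any $t\in K$, there are distinct $z,z'\in Z^{l+1}$ with
\[\sum_{i\leq l}c_i(z_i-z'_i)+t(z_{l+1}-z'_{l+1})=0.\]
Necessarily $z_{l+1}\neq z'_{l+1}$, so $t\in\dcl(Bzz')$.

Let $a$ be any finite tuple and choose a finite tuple $\bar z$ from $Z$ with $a\in\dcl(B\bar z)$. For $C\supseteq B$, set
\[E(C)=\{i:z_i\in\acl(Cz_{<i})\}.\]
Given $C'\supseteq B$, choose $C$ with $B\subseteq C\subseteq C'$, $C\setminus B$ finite and $E(C)=E(C')$. For each $i$, the type $\tp(z_i/C'z_{<i})$ does not divide over $Cz_{<i}$. If $i\in E(C)$, this holds by algebraicity. If $i\notin E(C')$, it follows from \eqref{eq_rankone}. By left transitivity, $\tp(\bar z/C')$ does not divide over $C$, and so neither does $\tp(a/C')$. Thus $T$ is supersimple after naming $B$. Hence $T$ is supersimple.

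It remains to compute the rank. An inp-pattern of depth $r$ with mutually indiscernible rows gives a forking chain of length $r$, so $\SU(K)\geq r$. Conversely, let $t\in K$ and take $\bar z$ from $Z$ with $t\in\dcl(B\bar z)$. By \eqref{eq_rankone}, each $z_i$ has SU-rank at most one over $B$. Let $B'$ be the union of $B$ with a maximal subtuple of $\bar z$ independent from $t$ over $B$. Each remaining $z_i$ forks with $t$ over $B'$, so $\bar z\subseteq\acl(B't)$. Therefore $t$ is interalgebraic over $B'$ with an independent tuple $\bar u=(u_1,\ldots,u_s)$ of elements of rank one, where $s=\SU(t/B')=\SU(t/B)$.

Choose successively Morley sequences $J_i$ in $\tp(u_i/B'J_{<i}u_{>i})$. By independence these types are non-algebraic, so $J_1\times\cdots\times J_s$ is a grid of realizations of $\tp(\bar u/B')$. Let $\rho(x,\bar y)\in\tp(t,\bar u/B')$ have a bounded finite number of solutions $\bar y$ for each $x$. The rows
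\[\big(\exists\bar y\,(\rho(x,\bar y)\wedge y_i=c):c\in J_i\big),\qquad 1\leq i\leq s,\]
form an inp-pattern. Thus $s\leq r$, and $\SU(K)=r$.
\end{proof}

\subsection{The topological case}

We now assume that some member of $\Nb$ is not syndetic. We first find a member which plays the role of a bounded neighborhood. The set $S$ in the proof is an analogue of the guarding sets of \cite[Section 5]{J5}.

\begin{lemma}\label{lem_bounded}
There is a symmetric $Y\in\Nb$ with the following property: for every $U\in\Nb$, there is $V\in\Nb$ such that $tY\lesssim U$ for all $t\in V$.
\end{lemma}
\begin{proof}
A \emph{system} of length $d$ consists of symmetric sets $U_1,\ldots,U_d\in\Nb$ and countably infinite sets $S_1,\ldots,S_d$, such that $S_i$ is $\Sigma_{2r}U_i$-separated and $S_l\subseteq U_i$ whenever $l\neq i$.

There is no system of length $r+1$. Indeed, each row $(s+\Sigma_rU_i:s\in S_i)$ would consist of disjoint sets, and for $s_i\in S_i$, the element $s_1+\cdots+s_{r+1}$ would lie in every $s_i+\Sigma_rU_i$. So we can take a system of maximal length $d\geq 0$. Put $Y=\bigcap_iU_i$ and $S=\bigcup_iS_i$, with $Y=K$ if $d=0$. If $U'\in\Nb$ is symmetric and contains $S$, then $Y\lesssim\Sigma_{2r}U'$. For otherwise $Y$ would have an infinite $\Sigma_{2r}U'$-separated subset, which together with $U'$ would extend the system.

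Given $U\in\Nb$, use Proposition \ref{prop_sum} to choose a symmetric $U'\in\Nb$ with $\Sigma_{2r}U'\lesssim U$. Then
\[tS\subseteq U'\ \Longrightarrow\ tY\lesssim U.\]
This is clear for $t=0$, and otherwise follows from the previous paragraph applied to $t^{-1}U'$. The right-hand side is a countable disjunction of formulas in $t$. By compactness, the implication remains true with $S$ replaced by a finite subset $S_0$. Take for $V$ the intersection of the sets $s^{-1}U'$, for $s\in S_0\setminus\{0\}$.
\end{proof}

Fix such a $Y$, and $V_0\in\Nb$ such that $tY\lesssim Y$ for all $t\in V_0$. Let $Y$ and $V_0$ be defined over $M$, and set
\[R=\{t\in K:tY\lesssim cY\text{ for some }c\in M^\times\}.\]
This set is $\bigvee$-definable, that is, a union of a small number of definable sets. It contains $M$ and $V_0$.

\begin{prop}\label{prop_ring}
The set $R$ is a proper subring of $K$ with fraction field $K$. For any $t_0,\ldots,t_r\in K$, there is $i$ such that $t_i\in\sum_{j\neq i}Rt_j$.
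\end{prop}
\begin{proof}
We start by showing that
\begin{equation}\label{eq_directed}
\text{for all $c,c'\in M^\times$, there is $c''\in M^\times$ with $cY+c'Y\lesssim c''Y$.}
\end{equation}
Choose $U\in\Nb$ with $U+U\lesssim Y$, and let $V$ be given for $U$ by Lemma \ref{lem_bounded}. The set $c^{-1}V\cap c'^{-1}V$ is in $\Nb$, so it contains some $e\neq 0$. Then $cY+c'Y\lesssim e^{-1}Y$. For a fixed number of translates, this is a condition on $e$ definable over $M$, so it is satisfied by some element of $M^\times$. This proves \eqref{eq_directed}.

If $tY\lesssim cY$ and $t'Y\lesssim c'Y$, then $(t-t')Y\lesssim cY+c'Y$ and $tt'Y\lesssim cc'Y$. So $R$ is a ring. For $t\neq 0$, any non-zero $v\in V_0\cap t^{-1}V_0$ expresses $t$ as the quotient $tv/v$ of two elements of $R$.

Suppose that $R=K$. If $tY\lesssim cY$, then since $Y(M)$ is infinite, there are distinct $y,y'\in Y(M)$ with $t(y-y')\in c(Y+Y)$. Hence the sets $c(Y+Y)$, for $c\in M^\times$, cover $K$. By saturation, finitely many of them do. By \eqref{eq_directed}, we get $K\lesssim cY$ for some $c\neq 0$, and so $K\lesssim tY$ for all $t\neq 0$. Lemma \ref{lem_bounded} now shows that every member of $\Nb$ is syndetic, against our assumption.

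Finally, suppose that $t_i\notin\sum_{j\neq i}Rt_j$ for all $i\leq r$. Consider the rows
\[\Big(t_is+\sum_{j\neq i}t_jV_0:s\in V_0(M)\Big),\qquad i\leq r.\]
Each is infinite, and consists of disjoint sets because the difference of two distinct elements of $M$ is a unit of $R$. The path given by $s_0,\ldots,s_r$ contains $\sum_it_is_i$. This yields an inp-pattern of depth $r+1$, a contradiction.
\end{proof}

In the terminology of \cite{J5}, $R$ is a $W_r$-ring. The remaining step follows Sections 2 and 4 of that paper; we include the short argument.

\begin{prop}\label{prop_top}
The field $K$ has a definable V-topology.
\end{prop}
\begin{proof}
The intersection of a chain of valuation rings is a valuation ring. So every valuation ring of $K$ containing $R$ contains one which is minimal with this property. The minimal ones are pairwise incomparable, and they are proper by Fact \ref{f_val}(1).

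There are at most $r$ of them. Indeed, given $r+1$, with maximal ideals $\mm_0,\ldots,\mm_r$, Fact \ref{f_val}(2) and the Chinese remainder theorem provide elements $t_i\notin\mm_i$ such that $t_i\in\mm_j$ for all $j\neq i$. Then $\sum_{j\neq i}Rt_j\subseteq\mm_i$ does not contain $t_i$, contradicting Proposition \ref{prop_ring}.

Let $\Oo_1,\ldots,\Oo_d$ be the minimal ones, with maximal ideals $\mm_1,\ldots,\mm_d$. Their intersection $D$ is the integral closure of $R$, so it is $\bigvee$-definable. Choose $u\in D$ which lies in $\mm_1$ and in no other $\mm_j$. For $b\in D$, we have $b\notin\mm_1$ if and only if $1\in Db+Du$. Hence
\[\Oo_1=\{a/b:a,b\in D,\ 1\in Db+Du\}\]
is $\bigvee$-definable. Its maximal ideal $\mm_1=\{0\}\cup\{x\neq 0:x^{-1}\notin\Oo_1\}$ is then type-definable. By compactness, there is a definable $U$ with $\mm_1\subseteq U\subseteq\Oo_1$. The sets $cU$, for $c\in K^\times$, form a basis of neighborhoods of $0$ for the topology of the non-trivial valuation ring $\Oo_1$.
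\end{proof}

Putting the two cases together gives our main result.

\begin{thm}\label{th_main}
Let $T$ be the theory of an infinite field, possibly with extra structure, of finite burden $r$. Then exactly one of the following holds:
\begin{enumerate}
\item $T$ is supersimple and the field has SU-rank $r$;
\item every model of $T$ has a definable V-topology.
\end{enumerate}
\end{thm}
\begin{proof}
Propositions \ref{prop_simple} and \ref{prop_top} show that one of the two holds. A basis of neighborhoods of $0$ in a V-topology has no minimal member under inclusion. So in the second case, $T$ has the strict order property and is not simple.
\end{proof}

A dp-finite theory is NIP of finite burden, and a simple NIP theory is stable. So Theorem \ref{th_main} contains Johnson's theorem \cite{J5} that unstable dp-finite fields have definable V-topologies.

\subsection{Generically simple generics and other consequences}

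We recall the definitions of \cite{Sim}, in the case of the additive group and of a type $p\in S_1(M)$. The type $p$ is \emph{generically simple} if $b\ind_Ma$ implies $a\ind_Mb$, for all $a\models p$ and all tuples $b$. It is a \emph{generically simple generic} if moreover $a\ind_MBc$ implies $a+c\ind_MBc$, for all $a\models p$, $B\supseteq M$ and $c\in K$.

\begin{cor}\label{cor_equiv}
For an infinite field $K$ of finite burden, the following are equivalent:
\begin{enumerate}
\item $T$ is supersimple of finite SU-rank;
\item $T$ is simple;
\item $T$ does not have the strict order property;
\item $(K,+)$ has a generically simple generic over some model;
\item $K$ has no definable V-topology.
\end{enumerate}
\end{cor}
\begin{proof}
The implications (1)$\Rightarrow$(2)$\Rightarrow$(3) are standard, and (3)$\Rightarrow$(5)$\Rightarrow$(1) come from Theorem \ref{th_main} and its proof. In a simple theory, any generic type of $(K,+)$ witnesses (4).

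Assume that $p\in S_1(M)$ witnesses (4) and that (5) fails. Take a V-topology defined over $M$. It has an $M$-definable bounded neighborhood $U$ of $0$ such that $x\in U$ or $x^{-1}\in U$ for every $x\neq 0$. We claim that if $a\models p$ and $a\ind_Mb$, then $a\notin bU$. Since $bU$ is bounded, it has infinitely many disjoint translates. Extracting an indiscernible sequence, we find $c$ such that $c+bU$ divides over $Mb$, hence over $M$. By extension, we can move $c$ over $Mb$ so that $a\ind_M(b,c)$. Then $a+c\ind_M(b,c)$, so $a+c\notin c+bU$. This proves the claim.

Now take $a,b\models p$ with $b\ind_Ma$. Generic simplicity gives $a\ind_Mb$. So $a\notin bU$ and $b\notin aU$, contrary to the choice of $U$.
\end{proof}

A supersimple field has finitely many extensions of each degree (\cite{PP}; see also \cite{Wag}) and trivial Brauer group (\cite{PSW}). Hence a field of finite burden which fails either property has a definable V-topology. In the other direction, there are situations where no such topology can exist.

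\begin{cor}
Let $T$ be the theory of an expansion of an infinite field, of finite burden. If $T$ is pseudofinite, or has a model which is algebraic over a finite field, then $T$ is supersimple of finite SU-rank.
\end{cor}
\begin{proof}
In a pseudofinite structure, every non-empty definable family of sets has a minimal member. A field algebraic over a finite field has no non-trivial valuation or absolute value. In both cases, the second alternative of Theorem \ref{th_main} fails.
\end{proof}

By \cite{CKS}, the group $K^\times/(K^\times)^\ell$ is infinite for only finitely many primes $\ell$. In the inp-minimal case that argument leaves one possible exception, and \cite[Problem 19]{CS} asks whether it can occur. It cannot.

\begin{cor}\label{cor_powers}
If $K$ has burden $r$, then $K^\times/(K^\times)^\ell$ is infinite for at most $r-1$ primes $\ell$. In particular, if $K$ is inp-minimal, this group is finite for every prime $\ell$.
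\end{cor}
\begin{proof}
If $T$ is supersimple of finite rank, then $(K^\times)^\ell$ has the same SU-rank as $K^\times$, so its index is finite. Otherwise, fix a definable V-topology and a definable bounded neighborhood $U$ of $0$.

Let $\ell_1,\ldots,\ell_d$ be distinct primes such that $H_i=(K^\times)^{\ell_i}$ has infinite index, and let $m$ be their product. For each $i$, choose elements $(c_{i,j}:j<\omega)$ in distinct cosets of $H_i$. Raising them to the power $m/\ell_i$ keeps the cosets distinct, so we may assume that $c_{i,j}\in H_l$ for $l\neq i$. The products $c_\eta=\prod_ic_{i,\eta(i)}$ form a countable set. By saturation, there is $c\neq 0$ such that they all lie in
\[E=\{x\in K^\times:x\in cU\text{ and }x^{-1}\in cU\}.\]
The set $E\cdot E^{-1}$ is bounded, whereas $(K^\times)^m$ is not. So we can choose inductively $t_j\in(K^\times)^m$, for $j<\omega$, such that the sets $t_jE$ are disjoint. The $d$ rows $(c_{i,j}H_i:j<\omega)$ and the row $(t_jE:j<\omega)$ form an inp-pattern, since the path given by $\eta$ and $j$ contains $t_jc_\eta$. Thus $d+1\leq r$.
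\end{proof}

\subsection{An example and some questions}\label{sec_questions}

In Theorem \ref{th_main}, finite burden cannot be replaced by NTP$_2$.

\begin{ex}
Expand $\mathbb C$ by a predicate for the real algebraic numbers. This structure is NIP by \cite[Theorem 5.34]{DKN}, and it has the strict order property. For finite $A$, its automorphisms fixing the algebraic closure of $\mathbb Q(A)$ pointwise act transitively on the rest of $\mathbb C$. So every definable subset of $\mathbb C$ is countable or co-countable. In a V-topology, every element is a quotient of two elements of any given neighborhood of $0$, so neighborhoods are uncountable. Hence no two definable neighborhoods are disjoint, and there is no definable V-topology.
\end{ex}

Theorem \ref{th_main} is not an algebraic classification. Such a classification would have to decide whether supersimple fields of finite rank are pseudo algebraically closed, and our arguments say nothing about that. The following seems more accessible.

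\begin{question}
Suppose that a field of finite burden has no non-trivial definable valuation. Does it have only finitely many extensions of each degree?
\end{question}

Recall that a theory is \emph{strong} if it has no inp-pattern of infinite depth. In that generality, we have no bound on the dimension of charts.

\begin{question}
Is every strong expansion of a field without the strict order property simple?
\end{question}

\end{document}
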